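\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\F{\mathbb{F}}
\newcommand\eps{\varepsilon}
\newcommand\dalt{\operatorname{dalt}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{obs}[theorem]{Observation}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title[Turaev genus, connected sum, and mutation]{The Turaev genus is neither additive nor mutation invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Turaev genus of knots is not additive under connected sum, and that the failure of additivity can be arbitrarily large. We also construct mutant knots with different Turaev genera. The same examples work for the dealternating number. Our main tool states that almost all of the Conway spheres in a large alternating grid of tangles remain visible in a diagram of minimal Turaev genus.
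\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

Let $D\subset S^2$ be a link diagram with $c(D)$ crossings and $|D|$ connected components, whose all-$A$ and all-$B$ states have $s_A(D)$ and $s_B(D)$ circles. The union of the two corresponding state surfaces thickens to a neighborhood of the {\bf Turaev surface} of $D$, on which $D$ is alternating \cite{tur,dfkls}. The genus of this surface is
\[g_T(D)=\tfrac12\big(c(D)+2|D|-s_A(D)-s_B(D)\big).\]
The {\bf Turaev genus} $g_T(K)$ of a knot is the minimum of $g_T(D)$ over its diagrams. The {\bf dealternating number} $\dalt(K)$ is the least number of crossing changes that make some diagram of $K$ alternating \cite{adams}. Both invariants vanish exactly on alternating knots, both are subadditive under connected sum, and $g_T\le\dalt$ \cite{ak}.

It has been an open problem whether $g_T$ is additive and whether it is invariant under mutation \cite[\S5]{kk}; see also \cite{ck}. Our main results answer both questions.

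\begin{theorem}\label{T:Sum}
For every $k$ there are oriented prime knots $K_1,K_2$ with
\[\dalt(K_1\#K_2)\le g_T(K_1)+g_T(K_2)-k.\]
Hence the Turaev genus and the dealternating number both fail to be additive, by arbitrarily large amounts.
\end{theorem}

\begin{theorem}\label{T:Mut}
There are prime knots $K,K'$, related by one Conway mutation, with $g_T(K)\le\dalt(K)\le3<g_T(K')\le\dalt(K')$.
\end{theorem}

Earlier results pointed the other way. Abe proved additivity for adequate knots, and invariance under mutation of adequate diagrams \cite{abe}. Ito's spanning surface defect \cite{ito}, a lower bound for $g_T$, was shown to be additive by Knihs--Patel--Rugg--Sabloff and independently by Howie \cite{kprs}. No additive lower bound can by itself prove Theorem \ref{T:Sum}, so we need direct control over diagrams of minimal genus.

Kindred proved that the two state surfaces of a reduced diagram are end-essential in the thickened Turaev surface, and asked how their compressions in $S^3$ relate to the diagram \cite{kindred}. In our examples the two summands share compressible handles of these surfaces. To prove that each summand needs such handles on its own, we pass from knots to spatial graphs. The following definition is a variant of the marked graph diagrams of \cite{yosh}.

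\begin{definition}\label{D:graph}
A {\bf marked graph} $\Gamma\subset S^3$ is a connected union of disks, its {\it vertices}, and arcs, its {\it edges}. The ends of the edges cut the boundary of each vertex $v$ into $2d_v$ {\it sides}, labeled alternately $A$ and $B$. The edges and the $A$-sides form a link, the {\bf $A$-resolution}, whose components are the {\bf $A$-cycles}; likewise for $B$. We require both resolutions to be unlinks.
\begin{enumerate}[label=(\alph*)]
\item $\Gamma$ is {\bf prime} if, once bivalent vertices are erased, no two edges disconnect it.
\item In a {\bf diagram} $D$ of $\Gamma$, the vertices lie flat in $S^2$ and nothing crosses them. We write $D_A$ and $D_B$ for the resulting diagrams of the resolutions.
\item A {\bf filling} replaces each vertex by a connected alternating tangle diagram whose all-$A$ state joins the ends as the $A$-sides do.
\item A {\bf decoration} of $\Gamma$ is obtained by tying nonsplit alternating links into its edges by connected sum.
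\end{enumerate}
\end{definition}

All fillings of a diagram $D$ have the same Turaev genus, which we call $g_T(D)$:
\begin{equation}\label{E:gT}
2g_T(D)=c(D)+\sum_v(d_v-1)+2-s_A(D_A)-s_B(D_B).
\end{equation}
So diagrams of $\Gamma$ bound the Turaev genus of its fillings from above. Theorems \ref{T:Sum} and \ref{T:Mut} rest on the following converse.

\begin{theorem}\label{T:Rigid}
Every prime marked graph $\Gamma$ has a filling $K$ which is a prime knot and for which some decoration of $\Gamma$ has a diagram $D$ with $g_T(D)\le g_T(K)$.
\end{theorem}

Section \ref{S:overlay} sets up the accounting and the construction. Section \ref{S:proofs} deduces the main results from Theorem \ref{T:Rigid}, which we prove in Section \ref{S:visible}. We often use the following consequence of the formula for $g_T$.

\begin{obs}\label{O:smooth}
Smoothing a crossing or resolving a vertex never increases $g_T(D)$, and $g_T(D)$ is additive under connected sum of diagrams.
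\end{obs}

\section{State surfaces and overlays}\label{S:overlay}

Let $E$ be a diagram of an oriented link with signature $\sigma$ and nullity $\eta$, with $c_+$ positive and $c_-$ negative crossings. (The positive trefoil has $\sigma=-2$.) Define
\[2\eps_A(E)=c_++\sigma+\eta+1-s_A(E),\qquad 2\eps_B(E)=c_--\sigma+\eta+1-s_B(E).\]
The next lemma is an inequality of Dasbach--Lowrance \cite{dl}, with the nullity retained.

\begin{lemma}\label{L:GL}
The numbers $\eps_A(E)$ and $\eps_B(E)$ do not depend on the orientation. Each of $\eps_A(E)$, $\eps_B(E)$ and $g_T(E)$ is at least $\eta+1-|E|$.
\end{lemma}

\begin{proof}
All of these quantities are additive over the components of $E$, so assume that $E$ is connected. The Gordon--Litherland form \cite{gl} of the all-$A$ state surface has dimension $c(E)+1-s_A(E)$, signature $\sigma-c_-$, and nullity $\eta$. Thus $\eps_A(E)$ is $\eta$ plus the positive index of this form. The same holds for $\eps_B$ by taking mirror images. Finally, $g_T=\eps_A+\eps_B-\eta$.
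\end{proof}

Let $D$ be a diagram of a decoration of a marked graph $\Gamma$ with $\mu_A$ $A$-cycles and $\mu_B$ $B$-cycles. Abbreviate $\eps_A(D)=\eps_A(D_A)$ and $\eps_B(D)=\eps_B(D_B)$. Each decorated cycle is a nonsplit alternating link, so the $A$-resolution has nullity $\mu_A-1$, and
\begin{equation}\label{E:split}
\eps_A(D)\ge\mu_A-|D_A|,\qquad \eps_B(D)\ge\mu_B-|D_B|.
\end{equation}
Call an $A$-cycle {\bf isolated} if its component of $D_A$ contains no other $A$-cycle, and likewise for $B$. Then at most $2\eps_A(D)$ $A$-cycles, and also at most $2g_T(D)$, fail to be isolated.

\begin{lemma}\label{L:gamma}
The number $\gamma(\Gamma)=g_T(D)-\eps_A(D)-\eps_B(D)$ is the same for all diagrams $D$ of all decorations of $\Gamma$. It is additive under connected sum along edges.
\end{lemma}

\begin{proof}
Orient the two resolutions. Write $\sigma_A,\sigma_B$ for their signatures and $w$ for writhe. By \eqref{E:gT},
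\begin{equation}\label{E:gamma}
2\gamma=\sum_v(d_v-1)+2-\mu_A-\mu_B-\sigma_A+\sigma_B+\tfrac12\big(w(D_B)-w(D_A)\big).
\end{equation}
The diagram thickens each edge to a band, and each writhe is the total self-linking of a resolution framed by these bands and the vertices. Another diagram gives bands that differ by half twists. Each edge occurs once in each resolution, so a half twist changes the two writhes equally. Thus $\gamma$ is an isotopy invariant. The remaining claims follow by using connected sums of diagrams, since $g_T$, $\eps_A$ and $\eps_B$ all vanish on connected alternating diagrams.
\end{proof}

A {\bf web} is a connected union of two families of curves in $S^2$, the $A$-curves and the $B$-curves. Each family consists of disjoint arcs and circles. The two families have the same nonempty set of endpoints, and they otherwise meet transversally, in {\bf nodes}. Color the faces black and white in checkerboard fashion.

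The {\bf overlay diagram} of a web has a vertex in each face, obtained by shrinking that face and keeping the labels of its sides. At each node, an edge joining the two black corners crosses {\it over} an edge joining the two white corners. At each endpoint, an edge joins the black corner to the white corner.

In $D_A$, each $A$-curve is followed by an upper black strand and a lower white strand, which cross at the nodes. So an arc gives one unknot, and a circle gives a two-component unlink. The same holds for $D_B$. Hence the overlay diagram represents a marked graph $\Gamma$.

\begin{lemma}\label{L:overlay}
The overlay diagram $D$ of a web with $m$ circles has $g_T(D)=\gamma(\Gamma)+m$. Every filling of $D$ becomes alternating after $g_T(D)$ crossing changes, namely at every second node along each curve.
\end{lemma}

\begin{proof}
The component of $D_A$ along an arc has only nugatory crossings, so it has $\eps_A=0$. The component along a circle with $2j$ nodes has $c_+=s_A=j$, $\sigma=0$ and $\eta=1$, so it has $\eps_A=1$. The same holds for $B$. This proves the first claim.

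Whether an edge first passes over or under on entering a filled vertex depends only on whether the adjacent $A$-side is on its left or right. Opposite corners at a node agree in this respect, and adjacent corners disagree. So there is a choice of crossings at the nodes which makes the filled diagram alternating. It differs from $D$ at every second node along each curve. The alternating diagram has genus zero, and it has one state circle along each segment of the web. Changing a node fuses the two adjacent $A$-circles and the two adjacent $B$-circles. No two changed nodes are consecutive, so each change raises the genus by one.
\end{proof}

A level sphere between the black and white parts meets $\Gamma$ only at the endpoints of the web. With four endpoints, it is a Conway sphere. With two, it presents $\Gamma$ as the connected sum of a {\bf black graph}, closed up by a trivial arc below, and a {\bf white graph}, closed up by a trivial arc above. The cycles of each summand correspond to the curves of the web.

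\section{Proofs of main results}\label{S:proofs}

\begin{proof}[Proof of Theorem \ref{T:Mut}]
Let $a$ and $b$ be the left and right halves of a round circle, with endpoints $z_0$ at the bottom and $z_1$ at the top. Let $b'$ and $a'$ be the left and right halves of a long, thin, horizontal ellipse with the same center, with endpoints $z_0'$ and $z_1'$. Push a finger of $a'$ from the lower right across the central face until it pokes through $b'$ at the upper left. This gives a web with $A$-arcs $a,a'$, $B$-arcs $b,b'$, and six nodes. By Lemma \ref{L:overlay}, its graph $\Gamma$ has $\gamma(\Gamma)=3$, and every filling has $\dalt\le3$.

Color the outer face $H$ black. Apart from $H$ and three bigons, the faces are the left and right parts $X,X'$ of the central face, which are black, and two white faces $Y_0,Y_1$.

Form $\Gamma'$ by the mutation of the white part which exchanges $z_0$ with $z_0'$ and $z_1$ with $z_1'$. Its resolutions are again two-component unlinks. It has double edges $HX$ and $HX'$, a quadruple edge $Y_0Y_1$, and single edges $XX'$, $HY_0$, $HY_1$, $XY_0$, $X'Y_1$, so it is prime. Each cycle meets each side of the Conway sphere in one arc. So if we perform the mutation in a diagram, the writhes in \eqref{E:gamma} are unchanged, and $\gamma(\Gamma')=3$.

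Let $\bar a$ and $\bar b$ be the cycles of $\Gamma'$ which contain the black strands along $a$ and $b$. They contain the white strands along $a'$ and $b'$. Consider the loop $HY_0Y_1H$ which uses a white edge at a node of $a'\cap b'$. All of its edges lie on both $\bar a$ and $\bar b$. No edge of the loop $HXX'H$ lies on both.

If a diagram of a decoration of $\Gamma'$ had all four cycles isolated, these two loops would therefore meet only inside $H$. There they cross exactly once, which is impossible in $S^2$. By \eqref{E:split} and Lemma \ref{L:gamma}, every such diagram has $g_T\ge4$. Let $K'$ be the filling of $\Gamma'$ from Theorem \ref{T:Rigid}, and let $K$ be the same filling of $\Gamma$.
\end{proof}

We now describe the web for Theorem \ref{T:Sum}. Fix $r\ge1$, and set $n=4r+1$ and $h=64n$. Regard $S^2$ as the cylinder $(\R/8\Z)\times[-h-7,\,h+15]$, with coordinates $(x,y)$, whose bottom and top circles are collapsed to the endpoints $z_0$ and $z_1$. Draw the following curves.
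\[
\begin{array}{lll}
\text{the $B$-arc $b$:}& x=0, & \text{with a zigzag for } -h-4\le y\le20;\\
\text{the $A$-arc $a$:}& x=y, & \text{with a zigzag for } 2\le y\le h+14;\\
\text{the $A$-ribbon:}& x=y-2, & -h-5\le y\le15;\\
\text{the $B$-ribbon:}& x=4, & 3\le y\le h+13.
\end{array}
\]
In a {\it zigzag}, the arc traverses the given range three times: up, then down slightly to the right, then up slightly further to the right. A {\it ribbon} consists of $n$ long thin circles lying side by side, each surrounding a parallel copy of the given segment. Number the $A$-circles $\alpha_1,\dots,\alpha_n$ from bottom to top, and the $B$-circles $\beta_1,\dots,\beta_n$ from left to right. Choose the handedness of the picture so that an upward strand along $b$ passing over an upward strand along $a$ makes a negative crossing.

Let $P\ni(1,-h-5)$ and $Q\ni(5,15)$ be the faces in which the $A$-ribbon ends. Let $P'\ni(4,3)$ and $Q'\ni(4,h+13)$ be those in which the $B$-ribbon ends. Away from the ribbons and zigzags, the color of a point with $0<x<8$ is the parity of $\lfloor(x-y)/8\rfloor$. So these four faces have the same color, which we take to be black. The zigzags ensure the following.
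\begin{enumerate}[label=$(*)$]
\item Along $b$ one meets sides of $P,Q,P,Q$ in this order: just below the zigzag, at its upper turn, at its lower turn, and just above the zigzag. The same holds for $a$ with $P',Q'$.
\end{enumerate}
Also, $a$ has sides on $P$ and $Q$, and $b$ has sides on $P'$ and $Q'$.

Let $\Gamma_1$ and $\Gamma_2$ be the black and white graphs. A two-edge cut in either one gives a circle that meets the web only in one or two nodes. Away from the ends of the ribbons and zigzags the web is a grid, and the only such circles cut off a single bigon: at the tip of a thin circle, at the turn of a zigzag, or at $z_0$. So both graphs are prime.

\begin{prop}\label{P:white}
Every diagram $D$ of a decoration of $\Gamma_2$ has $\eps_A(D)+\eps_B(D)\ge r$.
\end{prop}

\begin{proof}
Otherwise fewer than $2r$ cycles of each type fail to be isolated. So there are isolated consecutive circles $\alpha=\alpha_i$, $\alpha'=\alpha_{i+1}$ with $i+1<n$, and isolated consecutive circles $\beta=\beta_j$, $\beta'=\beta_{j+1}$. Give $\alpha,\beta$ the label $1$, give $\alpha',\beta'$ the label $2$, and give all other curves the label $0$. Label each node by the labels of its $A$-curve and its $B$-curve.

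Identify $z_0$ with $z_1$, and regard this point as a node labeled $00$. Then $D$ yields a drawing of the web in $S^2$. Each node is drawn as the corresponding edge of $\Gamma_2$, and each segment is drawn as the corresponding side of a white vertex. In this drawing the segments are not crossed, and nodes with different labels are disjoint. It therefore suffices to find a $K_{3,3}$ minor in the web whose six branch sets use disjoint sets of labels.

Treat each thin circle and each zigzag as a single curve. The two ribbons cross at heights $6$ and $14$. In between, $a$ crosses $b$ at height $8$, $b$ crosses the $A$-ribbon at height $10$, and $a$ crosses the $B$-ribbon at height $12$. Take the following branch sets, where $X_1,X_2,X_3$ exclude $Y_1$ and $Y_2$.
\begin{itemize}
\item $Y_1$ is $\alpha'\cap\beta'$ at height $6$, with label $22$.
\item $Y_2$ is $\alpha\cap\beta$ at height $14$, with label $11$.
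\item $X_1$ follows $\alpha$ from $\beta'$ at height $6$ to $Y_2$, with labels $12$ and $10$.
\item $X_2$ follows $\alpha'$ from $Y_1$ to $\beta$ at height $14$, with labels $20$ and $21$.
\item $X_3$ follows $\beta'$ from $Y_1$ to height $12$, then $a$ to $\beta$, then $\beta$ to $Y_2$, with labels $02$ and $01$.
\item $Y_3$ starts on $b$ just above $X_2$ and follows $b$ to $z_1=z_0$. It continues along $a$ to height $0$, down $b$ to height $-6$, along $\alpha_n$ to height $2$, and up $b$ to just below $X_1$. It also follows $a$ from height $8$ to just before $X_3$. All of its nodes have label $00$.
\end{itemize}
Each $X_i$ is adjacent to each $Y_j$, a contradiction.
\end{proof}

For the black graph we use the Khovanov homology of tangles in an annulus, due to Asaeda--Przytycki--Sikora \cite{aps}. Let $\tau$ be an oriented tangle diagram in an annulus, with four ends on each boundary circle. Let $\xi$ be an isotopy class of four disjoint arcs joining the inner ends to the outer ends. The group $H_\xi(\tau)$ is the homology, over $\F_2$, of the Khovanov complex built from those states which consist of $\xi$ and closed circles. It has the usual skein exact sequence and K\"unneth formula. It is an isotopy invariant when graded by
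\[\delta=\#\{A\text{-smoothings}\}+\#\{\text{circles labeled }1\}-\#\{\text{circles labeled }X\}-c_-.\]
The next lemma is an annular version of the spanning tree bound in \cite{cks}.

\begin{lemma}\label{L:Kh}
Suppose the all-$B$ state of $\tau$ has $\kappa$ closed circles, and that $m$ components of the diagram $\tau$ miss the boundary. Then $H_\xi(\tau)$ is supported in gradings $\delta\ge\kappa-2m-c_-$.
\end{lemma}

\begin{proof}
We show $\delta+c_-\ge\kappa-2m$ by induction on the number of crossings. This is clear if there are none. Otherwise choose a crossing. Its $B$-smoothing preserves $\kappa$. Its $A$-smoothing lowers $\kappa$ by at most one and contributes one to $\delta+c_-$. If neither smoothing increases $m$, the exact sequence gives the claim.

If one does, some circle meets $\tau$ only at this crossing. If that circle is essential, no state contains $\xi$. If it bounds a disk, untwist the crossing. For a negative crossing this lowers both $c_-$ and $\kappa$ by one, and for a positive crossing it changes neither.
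\end{proof}

\begin{prop}\label{P:black}
Every diagram $D$ of a decoration $\Gamma_1'$ of $\Gamma_1$ has $\eps_A(D)+\eps_B(D)\ge2n-6$.
\end{prop}

\begin{proof}
If $|D_A|\le4$ and $|D_B|\le4$, this follows from \eqref{E:split}. We assume that $|D_A|\ge5$ and show that $\eps_B(D)\ge2n$. The case $|D_B|\ge5$ is the mirror image of this argument, with $A,a,\alpha_i,P,Q$ exchanged for $B,b,\beta_i,P',Q'$.

In its {\it standard position}, $\Gamma_1'$ lies in a level sphere $S_0$, except for the decorations, which lie in small balls, and the closing edge $e$, which runs just beneath $a$. Choose points $p\in P$ and $q\in Q$. The vertical lines through $p$ and $q$ in the projection $D$ form a circle $\ell\subset S^3$. Steps 1--3 show that $\ell$ is isotopic, relative to $\Gamma_1'$, to the corresponding circle for the standard position.

\smallskip\noindent{\it Step 1: two spheres.}
Call the strip between $\alpha_i$ and $\alpha_{i+1}$ a {\it gap}. It is a row of quadrilateral faces leading from $P$ to $Q$.

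Every $A$-cycle touches both $P$ and $Q$, so the components of $D_A$ are cyclically ordered in the annulus between these vertices. Hence they divide the cyclic sequence $a,\alpha_1,\dots,\alpha_n$ into intervals. There are at least five, so two adjacent intervals $I_1,I_2$ avoid $a$, $\alpha_1$ and $\alpha_n$.

For each of the three gaps that border $I_1$ or $I_2$, draw an arc from $p$ to $q$ in the region between the two corresponding components of $D_A$. We can choose it to cross each vertex in that gap once and otherwise to miss $D\setminus(P\cup Q)$. The vertical disks over these three arcs have boundary $\ell$, and they cut off two balls containing $I_1$ and $I_2$. Shrink these balls slightly, and call their boundaries $\Sigma_1$ and $\Sigma_2$.

Each $\Sigma_i$ meets $\Gamma_1'$ only in {\it slits}: one arc across $P$, one across $Q$, and one across each vertex in the two gaps that border $I_i$. The circle $\ell$ is parallel to a circle $\ell_i\subset\Sigma_i$ which separates the slits of one gap from those of the other.

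\smallskip\noindent{\it Step 2: the spheres are standard.}
Move $\Gamma_1'$ to its standard position, carrying everything along. The part of $\Gamma_1$ on either side of $\Sigma_i$ is connected, and $\Gamma_1'$ is nonsplit. So if a disk misses $\Gamma_1'$ and meets $\Sigma_1\cup\Sigma_2$ only in its boundary, then it is parallel to a disk without slits in $\Sigma_1\cup\Sigma_2$. No such disk meets an edge exactly once instead, because the spheres miss the $A$-cycles.

Innermost disk arguments therefore move the spheres off the balls containing the decorations. They also remove all circles of intersection with the white faces in $S_0$. Now $\Sigma_i$ meets $S_0$ in a single circle, its {\it equator}, which runs along the two gaps and crosses each white face at most once. The disk in $S_0$ that it bounds around $I_i$ contains neither end of $e$. So both hemispheres of $\Sigma_i$ are parallel to that disk, and we may push them close to it.

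\smallskip\noindent{\it Step 3: the circle $\ell$ is standard.}
Each half of $\ell_i$ is a path from $P$ to $Q$. Record its signed intersections with the white faces. The complement of the planar graph $\Gamma_1\setminus e$ consists of two balls joined along these faces, so the reduced word is a homotopy invariant. (The decorations do not affect this, since in each small ball the complement of the decoration retracts to the boundary annulus.) Thus $\ell_1$ and $\ell_2$ have the same reduced words. These can involve only faces in the gap between $I_1$ and $I_2$.

Isotope $\ell_1$ in $\Sigma_1$, avoiding the slits, to meet the equator minimally. Its words are then reduced, because each face meets $\Sigma_1$ in at most one arc. So $\ell_1$ misses the half of the equator that runs along the other gap, and it separates that half from the slits of the common gap. Hence $\ell_1$ runs just above and just below that half. No part of $\Gamma_1'$ lies over or under the $A$-ribbon, so $\ell_1$ is isotopic to the standard vertical circle.

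\smallskip\noindent{\it Step 4: the estimate.}
Choose disks $P_0\ni p$ in $P$ and $Q_0\ni q$ in $Q$ which meet the $B$-resolution only in the four sides listed in $(*)$. Removing them from $D_B$ leaves an annular tangle $\tau$. By Step 3, $\tau$ is isotopic to the tangle obtained in the same way from the standard position, up to twisting the annulus and turning it over.

The latter tangle has three vertical strands, coming from the zigzag of $b$. Its fourth strand contains $e$ and straightens to a helix, which passes beneath the other three at least $7n$ times. These four strands form a braid. The $n$ circles $\beta_j$ lie above $e$, so they shrink to small split circles. Finally, there are the decorations.

The vertical strands alternate in direction, so at least one is oriented like the helix. By our choice of handedness, the braid has $\nu\ge7n$ negative crossings, and its all-$B$ state $\xi$ consists of four spanning arcs. No other state of the braid does. So $H_\xi$ of the braid is $\F_2$, in grading $-\nu$.

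The reduced Khovanov homology of a nonsplit alternating link $J$ is nonzero and lies in grading $\delta=-\sigma(J)$, and the unreduced homology lies in gradings $-\sigma(J)\pm1$ \cite{mo}. By the K\"unneth formula, $H_\xi(\tau)$ is nonzero in some grading $\delta\le-\nu-\sigma_B+n$. Lemma \ref{L:Kh}, with $m\le n$, gives
\[c_-(D_B)-\kappa\ge\nu+\sigma_B-3n.\]
Since $s_B(D_B)\le\kappa+4$, we conclude that
\[2\eps_B(D)=c_-(D_B)-\sigma_B+(n+1)-s_B(D_B)\ge\nu-2n-3\ge4n.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Sum}]
We may assume that $k\ge1$. Take $r=k+6$, and let $K_i$ be the filling of $\Gamma_i$ from Theorem \ref{T:Rigid}. By Lemma \ref{L:gamma} and Propositions \ref{P:white} and \ref{P:black},
\[g_T(K_1)+g_T(K_2)\ge\gamma(\Gamma_1)+\gamma(\Gamma_2)+2n+k.\]
The same fillings turn the overlay diagram into a diagram of $K_1\#K_2$, for suitable orientations. The web has $2n$ circles, so Lemmas \ref{L:gamma} and \ref{L:overlay} give $\dalt(K_1\#K_2)\le\gamma(\Gamma_1)+\gamma(\Gamma_2)+2n$.
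\end{proof}

\section{Conway spheres in diagrams of bounded Turaev genus}\label{S:visible}

It remains to prove Theorem \ref{T:Rigid}. Erase the bivalent vertices of $\Gamma$, and let $g$ be the Turaev genus of some diagram of $\Gamma$. We build the filling $K$ in three stages.

First, replace each vertex with $2d\ge6$ ends by $10g+10$ concentric {\bf rings}, crossed by $2d$ radial arcs whose inner ends are joined in adjacent pairs. Make each intersection a 4-valent vertex, labeled as the crossings of an alternating filling would be. This gives a prime 4-valent marked graph $\widehat\Gamma$.

Second, fill each vertex of $\widehat\Gamma$ with a {\bf grid}. This is the alternating tangle whose Tait graph has $N'$ rows, each a path of $N''$ edges between two common terminals, with rungs joining corresponding interior vertices of adjacent rows. We take $\{N',N''\}=\{N,N+1\}$ with $N$ large. These numbers are coprime, so the grid has no closed components, and the two orders connect its ends in the two planar ways. We can therefore choose the orders so as to get a knot.

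Third, replace each crossing of each grid by a ball containing the alternating Montesinos tangle $T=\frac13+\frac23$, keeping the grid alternating. Call these balls {\bf sites}. The tangle $T$ connects its ends as a crossing does, so the result $K$ is a knot, and $g_T(K)\le g$. Collapsing the sites to points gives the {\it site graph}.

From now on, {\bf bounded} means bounded independently of $N$. A {\it puncture} of a surface is a point where it meets $K$.

\begin{lemma}\label{L:sites}
\begin{enumerate}[label=(\alph*)]
\item $K$ is prime, and the boundary of each site is incompressible in $S^3\setminus K$.
\item Let $S$ bound a site at distance more than $10$ from the corners of its grid. If a twice-punctured disk cuts the outside of $S$ into two tangles with four ends each, then one of these has boundary parallel to $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) As a sum of two nonintegral rational tangles, $T$ has no compressing disk and no local knot. A compressing disk outside the sites would make some site a cut vertex of the site graph, with two edges on each side. But at least three of its edges lead to the rest of its grid, which is connected.

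The site graph has no two-edge cut. Its edges have no local knots, because its $A$-resolution is an unlink. So every twice-punctured sphere that misses the sites is trivial. Innermost disk arguments now give (a).

(b) The neighbors of the site are pairwise joined by three internally disjoint paths which avoid it. Make the disk meet the other sites minimally. Any remaining circle of intersection is parallel to its boundary. An outermost one would give a sphere which meets the site graph in only two vertices and separates neighbors of our site, which is impossible.

So the disk misses the other sites. Its two punctures cannot separate the neighbors either. Hence one of the two tangles contains only initial arcs of two edges at our site. Adding that tangle to the site gives a ball whose boundary $S'$ meets each of the four edges once.

At least three faces of the grid are adjacent to the site. After removing circles of intersection with $S'$, these faces show that the four strands between $S$ and $S'$ are parallel. By the light bulb trick, $S'$ is parallel to $S$.
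\end{proof}

Deleting the nonalternating edges of a diagram leaves its {\it alternating pieces}. For a set $U$ of crossings, write $\partial U$ for the set of edges with exactly one end in $U$.

Armond and Lowrance \cite[\S4 and Theorem 1.5]{al} prove that every link has a diagram of minimal Turaev genus whose alternating decomposition graph is reduced. (This graph records the nonalternating edges between the pieces.) They also prove that in each genus there are only finitely many reduced graphs, up to changing the lengths of doubled paths. Fix such a diagram $D$ of $K$. By listing the pieces along each doubled path consecutively, we get the following.
\begin{enumerate}[label=$(**)$]
\item The pieces of $D$ can be ordered so that $|\partial U|$ is bounded whenever $U$ is a piece or an initial union of pieces.
\end{enumerate}

Next we locate a given grid within $D$. Suppose it has $M$ sites. Let $Y$ be the double branched cover of $K$. The $j$th site lifts to a Seifert space $Y_j$ with $H_1(Y_j)=\Z\oplus\Z/3$. So there are a class $\chi_j\in H^1(Y;\F_3)$ supported in $Y_j$ and a loop $\phi_j\subset Y_j$ with $\chi_j(\phi_j)\ne0$.

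The vertical arc at each crossing of $D$ lifts to a loop in $Y$. For a set $U$ of crossings, consider the classes in $H^1(Y;\F_3)$ which vanish on these loops at all crossings outside $U$. They correspond to the Fox 3-colorings which are monochromatic at every crossing outside $U$. Let $\rho(U)$ be the rank of evaluation on $\phi_1,\dots,\phi_M$, restricted to these classes. Then $\rho$ is monotone, $\rho(U)\le|U|$, and $\rho$ of the set of all crossings is $M$.

\begin{lemma}\label{L:rho}
\begin{enumerate}[label=(\alph*)]
\item At most $\rho(U)$ sites of the grid can be isotoped off the vertical arcs at the crossings outside $U$.
\item $\rho(U\cup U')\le\rho(U)+\rho(U')+|\partial U|$.
\item There is an increasing function $f\ge1$, independent of $N$, such that $\min\{\rho(U),\rho(U^c)\}\le f(|\partial U|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows by using the classes $\chi_j$. For (b), a coloring which is zero on $\partial U$ is the sum of its restrictions to the two sides.

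For (c), suppose that $|\partial U|$ is bounded. Let $V\subset S^3$ be a regular neighborhood of the crossings in $U$, together with the edges and regions all of whose crossings lie in $U$. The surface $F=\partial V$ has boundedly many components, handles and punctures. Let $\rho(V)$ be the rank of evaluation on the classes which vanish on the preimage of $S^3\setminus V$. A coloring counted by $\rho(U)$ is constant on each of the boundedly many components of $D\setminus V$, so boundedly many linear conditions make its class vanish on that preimage. Thus $\rho(U)-\rho(V)$ is bounded above. Similarly, so is $\rho(U^c)-\rho(S^3\setminus V)$.

Compress $F$ as far as possible along disks with at most one puncture, and discard spheres with at most two punctures. This takes boundedly many steps. Each step changes the two sides in $Y$ by at most two handles or, since $K$ is prime, by a ball. So their ranks change by a bounded amount.

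Now make $F$ meet the boundaries of the sites minimally. Every circle of intersection is essential and nonperipheral in both punctured surfaces. No piece of $F$ in a site is an unpunctured annulus, because $T$ is atoroidal and such an annulus would be boundary parallel. So each site that meets $F$ contains a component of $F$ or a piece of $F\setminus K$ with negative Euler characteristic, and no piece has positive Euler characteristic.

Hence $F$ meets boundedly many sites and edges. By the isoperimetric inequality in a square grid, all but boundedly many of the $M$ sites lie on one side of $F$. The other side has bounded rank.
\end{proof}

All the sets $U$ below will satisfy $|\partial U|\le W$ for a single bounded $W$. Call such a set {\bf small} if $\rho(U)\le f(W)$, and {\bf large} otherwise. Take $N$ so large that $M>10(f(W)+W)$. By Lemma \ref{L:rho}, exactly one of $U$ and $U^c$ is small, and subsets and unions of small sets are small. So the small sets form a tangle in the sense of Robertson--Seymour \cite{rs}; see \cite{mpss,lm} for related uses of width in knot theory. By $(**)$, some alternating piece $Z_0$ is large, and $|\partial Z_0|$ is bounded.

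The next lemma is the ``important separator'' bound of Marx and Chen--Liu--Lu \cite{marx,cll}, adapted to small sets. A set of crossings is {\it connected} if it spans a connected subgraph of $D$.

\begin{lemma}\label{L:important}
For bounded $w$, among the connected small sets $U$ with $|\partial U|\le w$ that contain a given crossing, at most $4^w$ are maximal.
\end{lemma}

\begin{proof}
More generally, fix a connected set $X$ and a set $C\subset\partial X$. Consider the family of those $U$ which contain $X$ and avoid the outer ends of the edges in $C$. Let $\lambda$ be the least value of $|\partial U|$ in this family, and let $X^*$ be a maximal member attaining it.

For any member $U$, the component of $U\cap X^*$ containing $X$ shows that $|\partial(U\cap X^*)|\ge\lambda$. By submodularity, $|\partial(U\cup X^*)|\le|\partial U|$. So every maximal member contains $X^*$.

If $\partial X^*=C$, then $X^*$ is the only maximal member. Otherwise choose an edge in $\partial X^*\setminus C$, and branch: either add it to $C$, or add its outer end to $X^*$. Each branch increases $\lambda+|C|$, which never exceeds $2w$.
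\end{proof}

Call a site {\bf visible} if it is a thickened disk of $S^2$ in which $D$ is alternating.

\begin{prop}\label{P:visible}
After an isotopy of $(S^3,K)$, all but boundedly many sites are visible.
\end{prop}

\begin{proof}
We treat the sites one at a time, ignoring those within distance $10$ of a corner. Once a site is visible, we leave it fixed and regard it as part of the projection sphere. Let $S$ bound the next site, and define small sets and $Z_0$ using its grid.

Put $S$ in Menasco's position \cite{men}. Thus $K$ lies in $S^2$ except at the crossing balls, $S$ meets the ball at a crossing $x$ in $k(x)$ saddles, and the four punctures lie on edges. Let $S_\pm$ be the spheres formed from $S^2$ using the upper or lower hemispheres of the crossing balls. Minimize the number of saddles, and then the number of curves in $S\cap S_\pm$. Then each curve bounds a disk of $S$ on the corresponding side of $S_\pm$, and no curve meets a crossing ball twice. This is \cite[Lemma 1]{men}, whose proof needs only Lemma \ref{L:sites}(a) and does not use alternation. Its isotopies sweep across balls that contain at most a trivial arc of $K$, so they avoid the fixed sites.

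\smallskip\noindent{\it Step 1: two trees with few leaves.}
Form a graph $G$ from the crossings in $Z_0$, each with four half-edges. Join two half-edges if they form an unpunctured edge of $D$. The others are {\it loose}, and their number is at most $q=|\partial Z_0|+8$.

Consider the curves of $S\cap S_+$ which meet a crossing ball in $Z_0$, and let $T_+$ be their dual tree. We claim that $T_+$ has at most $q$ leaves. A leaf is a disk bounded by an innermost such curve. If this disk contains an over-end of a crossing $x\in Z_0$, then $k(x)=0$, since otherwise its boundary would meet that ball twice. It then contains all four ends of $x$. At a crossing ball in $Z_0$ met by its boundary, the disk contains exactly one end, an under-end.

So the disk contains more under-ends than over-ends. Each edge of $G$ pairs an under-end with an over-end in the same region, so the disk contains a loose end. This proves the claim. The same holds for the tree $T_-$ defined using $S_-$.

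\smallskip\noindent{\it Step 2: linear growth.}
Give each half-edge at $x$ the length $k(x)$. The outer end of a half-edge determines a vertex of each tree $T_\pm$, and these assignments do not increase distances. We claim that, for a bounded $C$, every ball in $G$ of radius $t\ge\frac1{16}$ has total length at most $Ct$.

Match the $j$th unit segment of a half-edge, counted from its outer end, with the $j$th saddle at that crossing. Count saddles from the top for an over-end and from the bottom for an under-end. A saddle lies on four distinct curves, two in $S_+$ and two in $S_-$. Three of these lie within distance $j$, in the trees, of the outer end.

Take a ball of integer radius $t$ centered at an outer end, and consider the saddles matched with its segments. Each lies on three curves within distance $t$ of the center. By Step 1 there are at most $2qt$ such curves. The incidences between these saddles and the disks bounded by these curves form a simple bipartite graph in the sphere $S$. By Euler's formula there are at most $4qt$ saddles, so the ball has length at most $16qt$.

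An arbitrary ball lies in the union of four such balls and the half-edges at one crossing. The claim follows.

\smallskip\noindent{\it Step 3: a large set without saddles.}
Set $w=2C+q$. Each component of $G$ has a loose end, so there are at most $q$ components, and one of them is large.

Suppose a large set lies in a ball of radius $t\ge\frac12$. Choose a maximal $\frac t4$-separated set of points in this ball. If there are at least two, then the balls of radius $\frac t8$ about them are disjoint and each has length at least $\frac t8$. So there are at most $16C$ points.

By Step 2 and averaging, around each point there is a radius in $[\frac t4,\frac t2]$ with at most $2C$ points of $G$ at exactly that distance. The crossings within that radius form a set $U$ with $|\partial U|\le w$. These boundedly many sets cover our large set, so one of them is large.

Repeat until the radius is less than $\frac12$. We obtain a large set $Z$ with $|\partial Z|\le w$ whose crossings are at mutual distance zero. Thus they have no saddles, and they are connected by unpunctured edges. Moreover, $Z$ lies outside our site. Otherwise the other $M-1$ sites would miss $Z$, contradicting Lemma \ref{L:rho}(a) for the small set $Z^c$.

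\smallskip\noindent{\it Step 4: a connected small set.}
The part of $S$ in $S^2$ and the crossing balls is connected. So it lies in one complementary disk $\Delta$ of a neighborhood of the subgraph of $G$ on $Z$.

If $D\cap\Delta$ is disconnected, separate its components by arcs across $\Delta$, and minimize their intersections with $S$ without adding saddles. The two ends of such an arc lie in the same component of $S_+\setminus S$. So if it met $S$, two consecutive intersections would lie on one curve, and an isotopy across a disk above $S_+$ would remove them. We may therefore shrink $\Delta$ so that $D\cap\Delta$ is connected.

The crossings in $\Delta$ form a connected small set $U$ with $|\partial U|\le w$. The site misses the vertical arcs at all other crossings.

\smallskip\noindent{\it Step 5: conclusion.}
Suppose first that $U\subset Z_0$. Then $D\cap\Delta$ is alternating, so Menasco's classification of Conway spheres applies \cite{men,thi}. Either $S$ has no saddles and meets $S^2$ in one circle, or it has two saddles, joined by four arcs with one puncture each.

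In the first case the site is visible. In the second, the four arcs cut $S^2$ into four disks. The outside of $S$ is the union of the tangles over two of these disks, glued along a twice-punctured disk. By Lemma \ref{L:sites}(b), $S$ is parallel to the boundary of one of them. The region of parallelism contains no other site, and our site cannot contain $Z$. So again we can make the site visible.

Suppose instead that $U\not\subset Z_0$. Then either $U\subset Z_0^c$, or $U$ contains an end of an edge in $\partial Z_0$. By Lemma \ref{L:important}, $U$ lies in one of boundedly many small sets which depend only on the grid. By Lemma \ref{L:rho}(a), this happens for boundedly many sites.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Rigid}]
We modify $D$ in three steps, none of which increases its genus.

\smallskip\noindent{\it Step 1: the slopes at the visible sites.}
Measure slopes on each site in its original coordinates. Then the two resolutions of the crossing that it replaced have slopes $0$ and $\infty$, and $T$ has fraction $\frac13+\frac23=1$.

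In a visible site, the two crossingless tangles in the plane of $D$ have slopes $u,u'$ which are Farey neighbors. The diagram in the site is connected and alternating. So the fraction $1$ lies in the interior of one of the two arcs between $u$ and $u'$, namely the arc $J$ of slopes of rational tangles that alternate in the same way. Any rational tangle with slope in $J$ can be substituted without increasing $g_T(D)$. Farey edges do not cross, so $J$ contains the neighbors $0$ and $\infty$ of $1$.

Substitute the $A$-resolution at every visible site. Each $A$-face of a grid whose sites are all visible becomes a split unknot. By Lemma \ref{L:GL}, at most $2g$ of these unknots meet another link component in the new diagram. But wherever the substituted slope is interior to $J$, the two new strands form a connected diagram. So this happens at boundedly many sites. The same holds for the $B$-resolution.

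Thus all but boundedly many sites are visible with $\{u,u'\}=\{0,\infty\}$. Call these sites {\it good}. In $D$ we may replace a good site by either of its resolutions, or by a 4-valent vertex with its original labels.

\smallskip\noindent{\it Step 2: from grids to vertices.}
Since $N$ is large, each grid's Tait graph has a row and a column of horizontal edges which are all good. Make their common edge a vertex. Resolve the others, contracting the rest of the row and deleting the rest of the column.

What remains of the Tait graph is attached at the two terminals, one connected piece at each. These pieces represent nonsplit alternating connected summands. So we obtain a diagram $\widehat D$ of a decoration of $\widehat\Gamma$, with $g_T(\widehat D)\le g_T(K)\le g$.

\smallskip\noindent{\it Step 3: from rings to vertices.}
At most $4g$ cycles fail to be isolated in $\widehat D$. For each vertex of $\Gamma$ that was replaced by rings, number the rings from the outside. There is an odd-numbered ring $R$, neither first nor last, all of whose adjacent faces are isolated cycles.

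Each edge of $R$ is the only edge on both its $A$-cycle and its $B$-cycle. So, together with its decorations, it crosses nothing else. It is thus a connected summand of the diagram, which we replace by a crossingless arc. Now $R$ is an uncrossed circle in $S^2$.

The inner and outer parts of the graph are connected and leave $R$ on opposite sides, so they lie on opposite sides of $R$. Smooth everything on the inner side and discard the closed circles. Together with $R$, this leaves a connected alternating tangle, which we may replace by a single vertex.

This vertex is a disk spanning $R$ in the complement of the outer part. We must compare it with the original planar disk. Both disks miss the outer part, so the pushoffs of $R$ into them have linking number zero with every loop formed from $R$ and the outer part. Applied to the boundaries of the faces just outside $R$, this shows that the two disks frame each edge of $R$ in the same way. Since the graph is nonsplit, the disks are isotopic.

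Finally, resolve the vertices on the rings outside $R$ so that each ring shifts the radial arcs by one step, alternately clockwise and counterclockwise. The number of these rings is even, so the shifts cancel. The result is a diagram of a decoration of $\Gamma$ whose genus is at most $g_T(K)$.
\end{proof}

\section{Questions}\label{S:questions}

Our knots are enormous, and the proof of Theorem \ref{T:Sum} does not compute their Turaev genera exactly.

\begin{question}
Does additivity fail for some pair of knots of Turaev genus at most two? Is having Turaev genus one invariant under mutation?
\end{question}

The decorations in Theorem \ref{T:Rigid} appear because we cannot remove an alternating summand that a diagram hides.

\begin{question}
Is $g_T(K\#J)=g_T(K)$ whenever $J$ is alternating?
\end{question}

In our examples the saving is unbounded, but it is a small fraction of the genus.

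\begin{question}
Is there a constant $C$ such that $g_T(K_1)+g_T(K_2)\le C\,g_T(K_1\#K_2)$ for all knots? Can a single mutation change $g_T$ by an arbitrarily large amount?
\end{question}

\end{document}
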